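\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{Universal self-similar blow-up and onset of dissipation for an unforced inviscid dyadic model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The unforced inviscid dyadic model is studied for shell ratios $\lambda\geq2^{5/2}$, a range which includes the standard model of the 3D Euler equations. Every non-zero regular solution, of arbitrary sign, is proved to blow up in an asymptotically self-similar way. The profile and the scaling exponent do not depend on the initial condition, and the exponent is anomalous: the spectrum at the singular time is steeper than Kolmogorov's. Self-similarity persists after the singularity, and energy dissipation sets in according to a universal power law.
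\end{abstract}

\section{Introduction}

We consider the dyadic model
\begin{equation}\label{model}
\left\{
\begin{array}{ll}
X_0(t)=0, & \\
\dot X_n(t)=k_{n-1}X_{n-1}^2(t)-k_nX_n(t)X_{n+1}(t), & \qquad n\geq1,
\end{array}
\right.
\end{equation}
where $k_n=\lambda^n$. It goes back to Desnyansky and Novikov \cite{DN}, and its mathematical study as a model of the Euler equations began with \cite{FP}, \cite{KP}; see \cite{CDF} for a survey. The value $\lambda=2^{5/2}$ is the one used for three-dimensional flows in \cite{FP}, \cite{CFP}, \cite{CZ}. Throughout the paper we assume $\lambda\geq2^{5/2}$.

Three groups of results are relevant here: i) regular solutions blow up in finite time \cite{FP}, \cite{KP}, \cite{KZ}; ii) positive solutions eventually dissipate energy, and the Kolmogorov (K41) scaling $X_n\sim k_n^{-1/3}$ appears in the attractor of the forced model \cite{CFP} and in the decaying self-similar solutions of Barbato, Flandoli and Morandin \cite{BFM}; iii) the cascade has a regularizing effect, which gives upper bounds with explicit exponents for positive solutions \cite{BMR}, \cite{BM}, \cite{CZ} and, for $\lambda>2^{3/2}$, the sharp regularity threshold of the viscous model \cite{Zh}.

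None of these results identifies the singularity which separates the conservative regime from the dissipative one. The proofs of blow-up show only that some norm cannot stay finite, and the explicit blow-up solutions of \cite{BFM} are not regular at any time. In \cite{BFM} it is asked, for large times, whether general solutions select a self-similar solution and whether they may deviate from K41 scaling. We answer these two questions at the singular time.

There is a long-standing conjecture on this point, based on numerical and formal studies of shell models \cite{DG}, \cite{UE}, \cite{M1}, \cite{M2}. Energy should reach $n=\infty$ as a self-similar front which forgets the initial condition, with an exponent determined by a nonlinear eigenvalue problem rather than by dimensional analysis. A similar picture is known for diffusion models of turbulence, where the front leaves behind a spectrum steeper than Kolmogorov's and is followed, after the singular time, by a reflected self-similar wave \cite{CN}, \cite{TNGM}, \cite{NG}. The closest rigorous result we know is due to Kim \cite{Kim}, who constructs with computer assistance a self-similar front for the GOY and Sabra models and proves that it is locally stable. An asymptotically self-similar blow-up for a viscous mixed model is announced in \cite{CDP}. These results concern particular solutions and their perturbations. Universality is a global statement, and the numerical evidence in \cite{CST} shows that a shell model may have many profiles.

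We prove the conjecture for system~\eqref{model}. There are an exponent $\alpha$ and a function $U$, depending only on $\lambda$, such that \emph{every} non-zero solution with $k_nX_n(0)\to0$ satisfies
\begin{equation}\label{intro}
X_n(t)=\frac c\lambda\,k_n^{-\alpha}\Big[U\big(c\,k_n^{1-\alpha}(t-T)\big)+o(1)\Big],\qquad n\to\infty,
\end{equation}
uniformly up to its blow-up time $T$. The initial condition enters only through the two numbers $T$ and $c$. No assumption is made on its sign, size or shape. The exponent lies in $(3/5,1)$, so the spectrum $X_n(T)$ is a pure power law \emph{steeper than K41}.

We then cross the singular time. Formula~\eqref{intro} remains true for $t-T$ positive and of order $k_n^{\alpha-1}$. Dissipation begins exactly at time $T$, and the energy lost up to time $t$ is of order $(t-T)^{2\alpha/(1-\alpha)}$.

The main difficulty is that a general solution may contain several fronts chasing each other, so that linearization around the profile is not enough. Moreover system~\eqref{model} does not preserve order, because $X_{n+1}$ acts negatively on $X_n$. Our main tool is a hidden maximum principle. After normalization, the profile is described by a relation $x_n=P(x_{n-1})$ between consecutive components. The defect $D_n=x_n-P(x_{n-1})$ compares the steepness of a solution with that of the profile, as in the theory of travelling waves \cite{KPP}. We show that a suitable combination $D_n-\theta(x_n)D_{n+1}$ keeps its sign, up to errors which can be controlled. Invariant regions were introduced for the dyadic model in \cite{BMR}. The new feature of ours is that the exact profile lies on their boundary, so that nothing is lost in the exponent.

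Some problems remain open. Our estimates use $\lambda\geq2^{5/2}$ in an essential way and do not cover smaller ratios, in particular the value $\lambda=2$ of \cite{BFM}. We also give no rate for the error in~\eqref{intro}.

\section{Regular solutions, their lifespan and a priori bounds}

Let $\eps=\lambda^{-2}\leq1/32$ and $W_n=\lambda^{n+1}X_n$. System~\eqref{model} becomes
\begin{equation}\label{W}
\dot W_n=W_{n-1}^2-\eps W_nW_{n+1},\qquad W_0=0.
\end{equation}
This is a locally Lipschitz differential equation in the space $c_0$ of sequences which tend to zero, with the supremum norm.

\begin{definition}
An initial condition is regular if $k_nX_n(0)\to0$. The corresponding regular solution is the maximal solution of~\eqref{W} in $c_0$, and $[0,T)$ denotes its interval of existence. A continuation of it is a sequence of $C^1$ functions on $[0,\infty)$ which satisfies~\eqref{model} and agrees with the regular solution on $[0,T)$.
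\end{definition}

We write $\|X\|_s^2=\sum k_n^{2s}X_n^2$. Every initial condition with $\|X\|_1<\infty$ is regular. Regular solutions conserve the energy $\|X\|_0^2$, because $k_nX_n^2X_{n+1}\to0$. Hence, if $T<\infty$, each component has a limit $X_n(T)$, while $\sup_n|W_n|$ is unbounded on $[0,T)$. A continuation exists by the Galerkin construction of \cite{BFM}, started from $X(T)$.

\begin{lemma}\label{apriori}
Every non-zero regular solution has $T<\infty$. Moreover there are constants $\delta>0$, $K_0\geq12\delta$ and $C$, depending on the solution, such that $V_n:=W_n+\delta$ satisfies, for all $n\geq1$ and $t\in[0,T)$:
\begin{enumerate}[i)]
\item $\max(\delta/2,|W_n|)\leq V_n\leq C/(T-t)$;
\item $V_{n+1}\leq2.2\,V_n+K_0$;
\item if $V_n\geq K_0$, then $V_{n+1}\leq2.2\,V_n$, $\;V_{n+1}^3\leq2.2\,V_n^2V_{n+2}$ and $\dot V_n>0$.
\end{enumerate}
\end{lemma}

The proof is given in the Appendix.

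\section{Universality of the blow-up and its consequences}

\begin{theorem}\label{main}
Let $\lambda\geq2^{5/2}$. There exist $B\in(1.69,2)$ and an increasing function $U:(-\infty,0]\to(0,1]$ with $U(-\infty)=0$ and $U(0)=1$, depending only on $\lambda$, with the following property. Let
\[
\alpha=1-\frac{\log B}{\log\lambda}.
\]
For every non-zero regular solution of system~\eqref{model} there is $c>0$ such that
\begin{equation}\label{conv}
\lim_{n\to\infty}\ \sup_{0\leq t\leq T}\Big|k_n^\alpha X_n(t)-\frac c\lambda\,U\big(c\,k_n^{1-\alpha}(t-T)\big)\Big|=0.
\end{equation}
In particular $k_n^\alpha X_n(T)\to c/\lambda$. The profile satisfies
\begin{equation}\label{pantograph}
U'(s)=B^{-2}U(s/B)^2-\eps B\,U(s)U(Bs).
\end{equation}
\end{theorem}

\begin{theorem}\label{after}
The function $U$ extends to a positive solution of~\eqref{pantograph} on $\mathbb R$, depending only on $\lambda$, such that every continuation of a non-zero regular solution satisfies
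\[
\lim_{n\to\infty}k_n^\alpha X_n\Big(T+\frac{s}{c\,k_n^{1-\alpha}}\Big)=\frac c\lambda\,U(s)
\]
locally uniformly in $s\in\mathbb R$. The energy is constant on $[0,T]$, and there is $C>0$ such that, for $t>T$ close to $T$,
\[
C^{-1}(t-T)^{\frac{2\alpha}{1-\alpha}}\leq\|X(0)\|_0^2-\|X(t)\|_0^2\leq C\,(t-T)^{\frac{2\alpha}{1-\alpha}}.
\]
\end{theorem}

The K41 value $\alpha=1/3$ would give a linear loss of energy, whereas here the power is larger than $3$. Theorem~\ref{main} also determines which norms blow up at time $T$.

\begin{corollary}
For every non-zero regular solution, $\|X(t)\|_s$ is bounded on $[0,T)$ if and only if $s<\alpha$. As $t\uparrow T$, it is of order $|\log(T-t)|^{1/2}$ for $s=\alpha$, and of order $(T-t)^{-(s-\alpha)/(1-\alpha)}$ for $\alpha<s<1$.
\end{corollary}

\begin{proof}
Note that $k_n^{1-\alpha}=B^n$. By~\eqref{conv} and Lemma~\ref{apriori}, $|W_n|\leq C\min(B^n,(T-t)^{-1})$, and $W_n\geq B^n/C$ for all large $n$ such that $B^n(T-t)\leq1$. It remains to sum over $n$.
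\end{proof}

For $\lambda=2^{5/2}$ it is customary to use the norms $(\sum2^{2sn}X_n^2)^{1/2}$. In that scale the threshold is $5/2-\log_2B\in(3/2,7/4)$, to be compared with the Onsager value $5/6$.

Theorem~\ref{main} is proved in the next three sections, and Theorem~\ref{after} in Section~\ref{s:after}.

\section{Existence of the profile}

If $W_n=MB^{n+2}x_n$ with $M>0$ constant, then~\eqref{W} reads
\begin{equation}\label{x}
\dot x_n=MB^n\,(x_{n-1}^2-q\,x_nx_{n+1}),\qquad q=\eps B^3.
\end{equation}
We look for $B$ and for an increasing bijection $P$ of $(0,1]$ such that the relations $x_{n+1}=P(x_n)$ are preserved by~\eqref{x}. If $Q$ is the inverse function of $P$ and $G(x)=Q(x)^2$, the condition is
\begin{equation}\label{P}
P'(x)\big(G(x)-qxP(x)\big)=B\big(x^2-qP(x)P(P(x))\big).
\end{equation}
For $q=0$ a solution is $P(x)=x^2$, $B=2$. We write $\partial=x\frac d{dx}$ and, for functions on $(0,1]$, $f_+=f\circ P$ and $f_-=f\circ Q$. Define
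\[
\rho=\partial\log P,\quad \kappa=\frac{qxP}G,\quad H=\frac{1-\kappa_+}{1-\kappa},\quad R=\frac{BP}x,\quad r=\frac{Bx^3}{PG},\quad g=\frac{(1-\kappa)G}x.
\]
It follows from the definitions that
\begin{equation}\label{ident}
\partial\log G=\frac2{\rho_-},\quad \partial\log\kappa=1+\rho-\frac2{\rho_-},\quad \kappa=\eps rR^2,\quad r_+R_+=R^2,\quad r_+\kappa_+=\eps R^4,
\end{equation}
and that~\eqref{P} is equivalent to each of
\begin{equation}\label{P2}
P'=Bx^2H/G,\qquad \rho=Hr,\qquad \rho=Bg_+/g.
\end{equation}

\begin{lemma}\label{profile}
Equation~\eqref{P} has a solution with $1.69<B<2$ and $P\in C^2(0,1]$, such that $g$ is decreasing and
\[
\max\big(B,2(1-\kappa_+)\big)\leq\rho\leq\tfrac{13}6,\qquad 2(1-\kappa)\leq r\leq\tfrac{27}{13},\qquad 1\leq H\leq1.1.
\]
\end{lemma}

\begin{proof}
\emph{Part 1. A fixed point.} Given a continuous $\rho:(0,1]\to[3/2,5/2]$, let $P(x)=\exp(-\int_x^1\rho(u)\,du/u)$, $B=\rho(1)$ and, for the moment, $q=\min(\eps B^3,1/4)$. Then $0<\partial\log\kappa\leq27/10$, so $\kappa\leq1/4$ and $H\geq1$.

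Let $\xi=(P(x)/x)^{9/5}$. Since $\rho\leq5/2$ we have $x/Q(x)\leq(P(x)/x)^{2/5}$, whence $\kappa\leq\xi/4$. Also $\kappa_+\geq\xi^{3/2}\kappa$. Therefore
\[
H-1=\frac{\kappa-\kappa_+}{1-\kappa}\leq\frac{\xi(1-\xi^{3/2})}{4-\xi}\leq\frac1{10},
\]
because $\max(1.1\,\xi-\xi^{5/2})=0.66\cdot0.44^{2/3}<0.4$. Put $f=x^2H/G$ and
\begin{equation}\label{map}
\tilde\rho(x)=xf(x)\Big/\int_0^xf(u)\,du.
\end{equation}
From $\partial\log(x^3/G)=3-2/\rho_-\in[5/3,11/5]$ we get $\frac53\cdot\frac1{1.1}\leq\tilde\rho\leq1.1\cdot\frac{11}5$, so $\tilde\rho$ takes values in $[3/2,5/2]$. The map $\rho\mapsto\tilde\rho$ is continuous for locally uniform convergence, and $\tilde\rho$ is $C^1$ with locally uniform bounds. The Schauder--Tychonoff theorem gives a fixed point. For it, $P'$ is a multiple of $f$. The multiple is $B$, because $P'(1)=B$ and $f(1)=1$. Thus~\eqref{P2} holds.

We shall use the following remark twice. If a $C^1$ function $\phi$ on $(0,1]$ is bounded, then $\partial\phi$ cannot be larger than a positive constant at all points where $\phi$ is close to its infimum, since otherwise $\phi\to-\infty$ as $x\downarrow0$. The symmetric statement holds for the supremum.

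\emph{Part 2. Lower bounds.} Let $\mu=r/(1-\kappa)=\rho/(1-\kappa_+)$. Since $\partial\log r=3-\rho-2/\rho_-$,
\begin{equation}\label{mu}
\partial\log g=-\frac{1+\kappa\rho-2/\rho_-}{1-\kappa},\qquad \partial\log\mu=2-\rho-\partial\log g.
\end{equation}
Suppose $d:=2-\inf\mu>0$. Then $2-\rho_-\leq d+2\kappa$. As $\rho,\rho_-\geq3/2$, this gives $1+\kappa\rho-2/\rho_-\geq-2d/3$. Hence $\partial\log\mu\geq2-\mu-8d/9$, which contradicts the remark. So $\mu\geq2$. It follows that $2/\rho_-\leq1/(1-\kappa)<1+\kappa\rho$. Thus $g$ is strictly decreasing, and $\rho>B$ on $(0,1)$ by~\eqref{P2}.

Let $\rho_0=\limsup_{x\downarrow0}\rho$. Since $H\to1$ as $x\downarrow0$, \eqref{map} gives $\rho_0\leq3-2/\rho_0$, that is $\rho_0\leq2$. Therefore $B\leq2$ and $q=\eps B^3$. Moreover $B=\rho(1)\geq2(1-B^3/32)$, which implies $B>1.69$.

Suppose $B=2$. Then $I(x):=\log(r(x)/2)=\int_x^{Q(x)}(\rho-2)\,du/u$ is positive and tends to $0$ as $x\downarrow0$. Since $\rho-2\geq r-2\geq2I$, we have $I(x)\geq2\log(Q(x)/x)\min_{[x,Q(x)]}I$. There are arbitrarily small $x$ at which $I$ attains its minimum over $[x,1/2]$, and $Q(x)/x\to\infty$. This is a contradiction, so $B<2$.

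\emph{Part 3. Upper bounds.} From $\rho=\mu(1-\kappa_+)$, \eqref{ident} and~\eqref{mu} we obtain
\[
(1-\kappa)\,\partial\log\rho=\Big(1-\frac2{\rho_-}\Big)-r\Big(1-\frac2\rho\Big)+\kappa\rho-r\kappa_+\rho_+.
\]
Since $\rho_+\geq r_+$, the last two terms add up to at most $\eps r(\rho R^2-R^4)\leq r\rho^2/128$. Suppose $\sup\rho>13/6$. Where $\rho$ is close to its supremum, the right-hand side is at most
\[
r\Big[\frac{\rho^2}{128}-\Big(1-\frac{1.1}\rho\Big)\Big(1-\frac2\rho\Big)\Big]
\]
plus an arbitrarily small error. The bracket is negative on $[13/6,5/2]$, because $(\rho-1.1)(\rho-2)/\rho^4$ is increasing there and exceeds $1/128$ at $13/6$. This contradicts the remark, so $\rho\leq13/6$. Finally~\eqref{map} gives $r=\rho/H\leq3-12/13$.
\end{proof}

From now on $B$ and $P$ are fixed. We write $f[a,b]=(f(a)-f(b))/(a-b)$, with $f[a,a]=f'(a)$. The lemma implies that $\kappa$ increases to $q<1/4$, that $\partial\log\kappa\leq9/4$, and that
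\begin{equation}\label{PG}
\tfrac{12}{13}\leq\partial\log G\leq\min\Big(\frac2B,\frac1{1-\kappa}\Big),\qquad G(x)\geq\tfrac34x,\qquad x^{13/6}\leq P(x)\leq\tfrac43x^2.
\end{equation}
Using also $G'\leq g/(1-\kappa)^2$, the monotonicity of $g$ and~\eqref{P2}, we get
\begin{equation}\label{div}
0<P'(x)\,G[a,x]\leq Cx\quad\text{for all }a,\qquad P'(x)\,G[a,x]\geq\tfrac{12}{13}x\quad\text{for }a\leq x.
\end{equation}

Let $u$ solve $u'=u\,g(u)$, $u(0)=1$, for $s\leq0$. By~\eqref{P} and uniqueness, $P(u(s))=u(Bs)$. In particular $u$ does not reach $0$ in finite time. The function $U(s):=u(s/B^2)$ increases from $0$ to $1$ and solves~\eqref{pantograph}.

\section{A maximum principle}

In this section $c$, $C$ and the constants in $O(\cdot)$ depend only on $\lambda$, and $a^+=\max(a,0)$. For $w,x,y\in(0,1]$ let
\[
\theta(x)=\frac B8\big(B-R(x)\big),\qquad S(w,x,y)=x-P(w)-\theta(x)\big(y-P(x)\big).
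\]
Both functions extend continuously to zero values of the variables. By~\eqref{PG}, $\theta'$ is bounded and $0\leq\theta(x)\leq\min(\frac12,\frac7{12}(1-x))$. Consequently
\begin{equation}\label{corner}
S(1,x,y)\leq-\tfrac5{12}(1-x).
\end{equation}

We want to show that both signs of $S(x_{n-1},x_n,x_{n+1})$ are preserved by the dynamics. To treat arbitrary initial conditions we need a version with errors, in which the amplitude $M$ of~\eqref{x} is allowed to drift. Fix a non-zero regular solution and let $V_n$, $\delta$, $K_0$ be as in Lemma~\ref{apriori}. Given a sign $\sigma=\pm1$ and numbers $M,\Lambda>0$, $K\geq K_0$, $t_0\in[0,T)$, define for $t\in[t_0,T)$
\[
m(t)=Me^{\sigma\Lambda K(t-t_0)},\qquad b_n=mB^n,\qquad x_n=\frac{V_n}{B^2b_n},\qquad \eta_n=\frac{Ke^{\Lambda K(t-t_0)}}{b_n}.
\]
Let $\psi(w)=(1+\sqrt w)(1-w)$ and $S_n=S(x_{n-1},x_n,x_{n+1})$. We say that condition $(\mathrm C_n)$ holds at a given time if
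\[
x_{n-1}\leq1,\qquad x_n<1,\qquad x_{n+1}<1,\qquad \Sigma_n:=\sigma S_n+\eta_n\psi(x_{n-1})>0,
\]
or else if $\sigma=-1$ and $x_{n-1}>1$.

\begin{theorem}\label{MP}
There exist $\Lambda>0$ and $\eta_*\in(0,1/32]$, depending only on $\lambda$, with the following property. Let $N\geq2$, $\Lambda K(T-t_0)\leq1$ and $\eta_N\leq\eta_*$ on $[t_0,T)$. Assume that $(\mathrm C_N)$ holds on $[t_0,T)$, and that $(\mathrm C_n)$ holds at $t_0$ for all $n\geq N$. Then $(\mathrm C_n)$ holds on $[t_0,T)$ for all $n\geq N$.
\end{theorem}

Two lemmas are needed. Let $v,w,x,y,z\in(0,1]$ stand for five consecutive components, and let
\[
\cL=B^{-1}(v^2-qwx)\,\partial_w+(w^2-qxy)\,\partial_x+B(x^2-qyz)\,\partial_y
\]
be the derivative along~\eqref{x}, in the time unit of the central one. Put
\[
p=P(w),\quad D_-=w-P(v),\quad D=x-p,\quad D_+=y-P(x),\quad D_{++}=z-P(y),
\]
so that $S=D-\theta D_+$, where $\theta=\theta(x)$, and $S_-:=S(v,w,x)=D_--\theta(w)D$. Using~\eqref{P} at the points $w$ and $x$, and $w^2=G(p)$, we find
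\begin{align*}
\cL D&=B^{-1}P'(w)\big(G(w)-v^2+qwD\big)-q\big(xy-pP(p)\big),\\
\cL D_+&=P'(x)\big(G[p,x]D+qxD_+\big)-Bq\big(yz-P(x)P(P(x))\big).
\end{align*}
Therefore
\begin{equation}\label{LS}
\cL S=B^{-1}P'(w)\big(G(w)-v^2\big)+E_0D+\Phi_0D_++Bq\theta P(x)D_{++},
\end{equation}
where
\begin{align*}
E_0&=q\big(B^{-1}wP'(w)-P(x)-pP[p,x]\big)-\theta P'(x)G[p,x],\\
\Phi_0&=-\theta'(x)(w^2-qxy)-qx+q\theta\big(Bz+BP(x)P[P(x),y]-xP'(x)\big).
\end{align*}
Let $\tilde w=w-\theta(w)D$, so that $\tilde w-P(v)=S_-$. If $\tilde w\in(0,1]$ we set
\[
A=B^{-1}P'(w)G[\tilde w,w],\qquad E=E_0+\theta(w)A,\qquad \Phi=\Phi_0+\theta E,
\]
and~\eqref{LS} becomes
\begin{equation}\label{LS2}
\cL S=B^{-1}P'(w)G[P(v),\tilde w]\,S_-+E\,S+\Phi\,D_++Bq\theta P(x)\,D_{++}.
\end{equation}
The effect of a change of amplitude is measured by
\begin{equation}\label{J}
J:=S-(w\partial_w+x\partial_x+y\partial_y)S=(\rho(w)-1)p-\theta(\rho(x)-1)P(x)+x\theta'(x)D_+.
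\end{equation}
The function $\theta$ was chosen so as to make $\Phi$ and $J$ positive under the conditions
\begin{equation}\label{LY}
\tau:=By/x\leq2.2,\qquad \zeta:=B^2z/x\geq\tau^3/2.2,
\end{equation}
which are those provided by Lemma~\ref{apriori}-\emph{iii}.

\begin{lemma}\label{positive}
There is $c>0$ such that, if~\eqref{LY} holds and $|S|\leq cx$, then $0.4\leq p/x\leq1.2$, $\;w/2\leq\tilde w\leq\min(1,2w)$, and
\[
\Phi>0,\qquad J\geq x/12.
\]
\end{lemma}

This is an elementary computation, which is carried out in the Appendix.

\begin{lemma}\label{contact}
Let $\eta>0$ and $\sigma=\pm1$. Assume that $|S|\leq\eta$, that $\sigma S_-$, $\sigma D_+$, $\sigma D_{++}$ are all $\geq-\eta$, and that $y\leq2x+\eta$, $z\leq2y+\eta$. Assume also that~\eqref{LY} holds if $x\geq\eta$. Then
\[
\sigma\cL S\geq c\,w\,(S_-)^+-C\eta(w+\eta).
\]
\end{lemma}

\begin{proof}
We may suppose $\eta\leq1$. If $\sigma=-1$, then $(S_-)^+\leq\eta$ and the first term on the right can be absorbed in the second. Let $C_1$ be a large constant.

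If $x\geq C_1\eta$, Lemma~\ref{positive} applies. By~\eqref{PG}, $x,y,z=O(w^2)$. By~\eqref{div}, all the coefficients in~\eqref{LS2} are $O(w)$. Those of $S_-$, $D_+$, $D_{++}$ are non-negative, and that of $S_-$ is at least $cw$ when $S_-\geq0$. The claim follows.

If $x\leq C_1\eta$, then $y,z,D,D_+,D_{++}$ are $O(\eta)$, and the last three terms of~\eqref{LS} are $O(\eta(w+\eta))$. The first term is $B^{-1}P'(w)G[P(v),w]D_-$ with $D_-=S_-+O(\eta)$, and we conclude by~\eqref{div}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MP}]
\emph{Part 1. Preliminary remarks.} By Lemma~\ref{apriori}, $x_{n+1}\leq2.2\,x_n/B+\eta_n$, and $(x_n,x_{n+1},x_{n+2})$ satisfies~\eqref{LY} when $x_n\geq\eta_n$. If $\sigma=-1$ and $j\geq N-1$, then $x_j$ is strictly increasing once it has reached $1$. Since $\theta\leq B^2/8$, we also have
\begin{equation}\label{crude}
0.45\,x_n-\tfrac12\eta_n-P(x_{n-1})\leq S_n\leq2x_n-P(x_{n-1}).
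\end{equation}
Note that $0\leq\psi(w)\leq2(1-w)$, and $\psi\geq1$ on $[0,1/4]$. For $\eta_*$ small and $n\geq N$ we deduce from~\eqref{crude} that
\begin{equation}\label{auto}
(\mathrm C_n)\text{ holds if }\ \sigma=1\text{ and }3x_{n-1}^2\leq\eta_n,\quad\text{or if }\ \sigma=-1\text{ and }V_n\leq3\delta.
\end{equation}
In the second case we used $2x_n\leq\eta_n/4$. In particular, on a compact subinterval of $[t_0,T)$ only finitely many of the conditions can fail.

\emph{Part 2. The first failure.} By~\eqref{corner} each condition is open. If the theorem is false, there is a first time $t_1>t_0$ at which some $(\mathrm C_n)$ with $n>N$ fails. At that time, for all $j\geq N$,
\begin{equation}\label{closed}
x_{j-1}\leq1\quad\Longrightarrow\quad x_j\leq1,\quad x_{j+1}\leq1,\quad \Sigma_j\geq0,
\end{equation}
and for $\sigma=1$ the premise is always true.

If $\sigma=1$ and $x_j=1$, then~\eqref{corner} and~\eqref{closed} give $x_i=1$ for all $i\geq j$, which is impossible since $x_i\to0$. If $\sigma=-1$, $x_{j-1}\leq1$ and $x_j=1$, then $\Sigma_j=P(x_{j-1})-1+\eta_j\psi(x_{j-1})\leq0$. So in every case there is $n>N$ with $x_{n-1}\leq1$ and $\Sigma_n=0$ at time $t_1$, while $\Sigma_n>0$ before. We shall get a contradiction by proving that the left derivative $\dot\Sigma_n(t_1)$ is positive.

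Write $(v,w,x,y,z)=(x_{n-2},\dots,x_{n+2})$, $\eta=\eta_n$ and $D_j=x_j-P(x_{j-1})$. Iterating $\sigma D_j=\sigma S_j+\theta(x_j)\sigma D_{j+1}$, with $\sigma S_j\geq-2\eta_j$ and $0\leq\theta\leq1/2$, we obtain
\begin{equation}\label{Dj}
\sigma D_j\geq-4\eta_j\qquad\text{for all }j\geq n.
\end{equation}
If $v\leq1$, then $\sigma S_-\geq-4\eta$ by~\eqref{closed}. If $v>1$, then $\sigma=-1$, and $v$ enters $\dot\Sigma_n$ only through $W_{n-2}^2$, with a coefficient of the sign of $P'(w)+\eta\psi'(w)$. This is positive for small $\eta_*$. We may therefore lower $v$ to $1$, and then $\sigma S_-\geq0$ by~\eqref{corner}. Thus Lemma~\ref{contact} applies with $4\eta$ in place of $\eta$.

\emph{Part 3. The derivative.} From~\eqref{W},
\[
\frac{\dot V_j}{B^2b_j^2}=x_{j-1}^2-qx_jx_{j+1}+O\big(\eta_j(x_{j-1}+x_j+x_{j+1})\big).
\]
Since $\partial_wS=O(w)$ and $x,y,z=O(w+\eta)$, and since $S=-\sigma\eta\psi(w)$, we get
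\[
\frac{\dot\Sigma_n}{b_n}=\sigma\cL S+O(\eta(w+\eta))+\eta\psi'(w)\,w^\sharp+\frac{\Lambda K}{b_n}\Big[J+\eta\big(\psi(w)-\sigma w\psi'(w)\big)\Big].
\]
Here $K/b_n\geq\eta/e$, and $w^\sharp:=\dot V_{n-1}/(B^2b_{n-1}b_n)$ is bounded and satisfies
\[
w^\sharp\geq\tfrac12\big((v-\eta)^+\big)^2-wx.
\]

By~\eqref{crude}, the quantities $x+\eta$ and $P(w)+\eta$ are comparable. We claim that the square bracket is at least $c(x+\eta)$. If $x/\eta$ exceeds a large constant, this follows from $J\geq x/12$. Otherwise $J\geq-C\eta^2$, and $w$ is small if $\eta_*$ is small, so that $\psi-\sigma w\psi'\geq3/4$. This proves the claim. Hence
\begin{equation}\label{final}
\dot\Sigma_n/b_n\geq-C_2\eta(w+\eta)+cw(S_-)^++\eta\psi'(w)w^\sharp+c\Lambda\eta(x+\eta).
\end{equation}

Choose first $w_0$ small and $C_3$ large, and then $\Lambda$ large. If $w\geq w_0$, then $x+\eta$ is bounded below and the last term of~\eqref{final} dominates. If $w\leq w_0$, then $\frac14\leq\sqrt w\,\psi'(w)\leq\frac12$, so the term $-wx$ in $w^\sharp$ is absorbed by the last term of~\eqref{final}. It remains to dominate the first term.
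\begin{enumerate}[1)]
\item If $w\leq C_3\eta$, the last term does so.
\item If $w\geq C_3\eta$ and $S_-\geq w/4$, the second term does so.
\item If $w\geq C_3\eta$ and $S_-<w/4$, then $x\leq C(w^2+\eta)\leq w/2$ and $P(v)=w-S_--\theta(w)D\geq w/2$. Thus $v^2\geq3w/8$, and the third term contributes $c\eta\sqrt w$, which is larger than $2C_2\eta w$.
\end{enumerate}
In all cases $\dot\Sigma_n(t_1)>0$.
\end{proof}

\section{Convergence to the profile}

We apply Theorem~\ref{MP} three times. The first application shows that the front cannot be weaker than self-similar.

\begin{lemma}\label{lower}
$\liminf_{n\to\infty}B^{-n}V_n(T)>0$.
\end{lemma}

\begin{proof}
Take $\sigma=-1$, $K=K_0$, $b=e^2K/\eta_*$ and $M=bB^{-N}$, with $N$ to be chosen. As long as $x_{N-1}\leq1$ we have $V_{N-1}\leq2b$. By Lemma~\ref{apriori} this gives $\dot V_N\leq L$, with $L$ independent of $N$ and $t_0$. Choose $t_0$ so that $L(T-t_0)\leq\delta$ and $\Lambda K(T-t_0)\leq1$. Then choose $N$ so that $V_n(t_0)\leq2\delta$ for all $n\geq N$. By~\eqref{auto}, all conditions hold at $t_0$, and $(\mathrm C_N)$ holds as long as $x_{N-1}\leq1$. Afterwards $x_{N-1}>1$, and $(\mathrm C_N)$ holds by definition. So Theorem~\ref{MP} applies.

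Suppose that $x_{n-1}\leq3/16$ on all of $[t_0,T)$ for some $n\geq N$. As in~\eqref{Dj}, $x_j\leq P(x_{j-1})+4\eta_j$ for $j\geq n$. By~\eqref{PG} and induction, $x_j\leq x_{j-1}/4+4\eta_j\leq3/16$. Hence $x_j\leq CB^{-j}$, and $\sup_jV_j$ is bounded on $[t_0,T)$, which is false. Therefore every $V_n$ with $n\geq N$ exceeds $cB^n$ at some time, with $c>0$ independent of $n$. For large $n$ it is increasing from that time on, by Lemma~\ref{apriori}-\emph{iii}.
\end{proof}

For a constant $M>0$ let $x_n^M=V_n/(MB^{n+2})$ and $S_n^M=S(x_{n-1}^M,x_n^M,x_{n+1}^M)$. By~\eqref{J},
\begin{equation}\label{dM}
\Big|\frac{d}{dM}\big(MS_n^M\big)\Big|=|J|\leq C\max_{|j-n|\leq1}(x_j^M)^2.
\end{equation}
We call $M$ \emph{admissible} if there are $N$, $t_0$ and $C$ such that $x_{n-1}^M\leq1$ and $S_n^M\geq-CB^{-n}$ for all $n\geq N$ and $t\in[t_0,T)$.

\begin{lemma}\label{adm}
If the assumptions of Theorem~\ref{MP} hold with $\sigma=1$, then $m(T)$ is admissible. Moreover, admissible numbers exist.
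\end{lemma}

\begin{proof}
By the theorem, $x_{n-1}^{m(T)}\leq x_{n-1}^{m(t)}\leq1$ and $S_n^{m(t)}\geq-CB^{-n}$. We have $m(T)-m(t)\leq C(T-t)$, and $x_j^{m(t)}\leq CB^{-j}/(T-t)$ by Lemma~\ref{apriori}-\emph{i}. Hence~\eqref{dM} gives $S_n^{m(T)}\geq-CB^{-n}$.

For the second claim take $K=K_0$, $N=2$, and $t_0$ with $\Lambda K(T-t_0)\leq1$. Here $\eta_n=K/(MB^n)$. Since $V_1$ is bounded on $[t_0,T)$ and $V_n(t_0)$ is bounded in $n$, \eqref{auto} shows that the assumptions hold for large $M$.
\end{proof}

The third application is a sliding argument on the amplitude.

\medskip

\begin{proof}[Proof of Theorem~\ref{main}]
Let $M_*$ be the infimum of the admissible numbers. By the last two lemmas, $0<M_*<\infty$ and $V_n\leq CB^n$ on $[0,T]$. Consider the functions
\[
s\longmapsto x_{N+j}^{M_*}(T+sB^{-N}),\qquad j\in\mathbb Z,\quad s\leq0.
\]
By the Ascoli--Arzel\`a theorem, every sequence $N\to\infty$ has a subsequence along which they converge locally uniformly. The limits $\xi_j(s)\in[0,1]$ solve~\eqref{x} with $M=M_*$. They satisfy
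\[
\bar S_j:=S(\xi_{j-1},\xi_j,\xi_{j+1})\geq0,\qquad P(\xi_{j-1})\leq\xi_j\leq2\xi_{j-1},\qquad \inf_j\xi_j(0)>0,
\]
and~\eqref{LY} holds wherever the central component is positive. The inequality $P(\xi_{j-1})\leq\xi_j$ is obtained as in~\eqref{Dj}. We claim that all $\bar S_j$ vanish identically.

\emph{Part 1. Strict positivity spreads.} If the claim is false, then after shifting the subsequence we have $\bar S_0(2s_0)>0$ for some $s_0<0$. Thus $\xi_0(2s_0)>0$. By the inequalities above all components are positive at that time, and so they remain positive. Lemma~\ref{contact}, with $\sigma=1$ and $\eta\downarrow\bar S_j$, gives
\[
\frac{d}{ds}\bar S_j\geq M_*B^j\big(c\,\xi_{j-1}\bar S_{j-1}-C\bar S_j\big)\qquad\text{on }[2s_0,0].
\]
By induction and~\eqref{corner},
\begin{equation}\label{strict}
\bar S_j>0\quad\text{and}\quad\xi_{j-1}<1\qquad\text{on }[s_0,0],\text{ for all }j\geq0.
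\end{equation}

\emph{Part 2. The amplitude can be lowered.} For small $\gamma>0$, and for large $N$ in the subsequence, take
\[
\sigma=1,\qquad t_0=T+s_0B^{-N},\qquad K=\frac{\gamma B^N}{\Lambda|s_0|},\qquad M=M_*e^{-2\gamma}.
\]
Then $\Lambda K(T-t_0)=\gamma$, $\;m(T)=M_*e^{-\gamma}$ and $M\eta_{N+j}=\gamma B^{-j}/(\Lambda|s_0|)$. So $\eta_N\leq\eta_*$ if $\gamma$ is small, and $K\geq K_0$ if $N$ is large.

Pick an admissible $M'\leq M_*e^\gamma$. By Lemma~\ref{apriori}-\emph{i}, $x_{N+j}^M(t_0)\leq CB^{-j}$ with $C$ independent of $\gamma$ and $N$. For $j$ large and $N$ large, \eqref{dM} therefore yields
\[
MS_{N+j}^M(t_0)\geq-C'B^{-N-j}-C\gamma B^{-2j},
\]
where only $C'$ depends on $\gamma$. Hence there is $j_0\geq1$, \emph{independent of} $\gamma$, such that $(\mathrm C_{N+j})$ holds at $t_0$ for all $j\geq j_0$, provided $N$ is large enough depending on $\gamma$.

For $0\leq j<j_0$, the condition $(\mathrm C_{N+j})$ holds on all of $[t_0,T)$ if $\gamma$ is small and $N$ is large, by~\eqref{strict} and uniform convergence. Lemma~\ref{adm} now says that $M_*e^{-\gamma}$ is admissible. This contradiction proves the claim.

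\emph{Part 3. Identification of the limit.} Since $\bar S_j\equiv0$ for all $j$ and $\theta\leq1/2$, we have $\xi_j=P(\xi_{j-1})$ for all $j$. The iterates under $P$ of any point of $[0,1)$ tend to zero, so $\xi_j(0)=1$. Equation~\eqref{x} reduces to $\xi_0'=M_*\xi_0\,g(\xi_0)$, whence $\xi_0(s)=u(M_*s)$. The limit does not depend on the subsequence. Setting $c=M_*B^2$, we have proved that
\[
B^{-N}W_N(T+sB^{-N})\longrightarrow c\,U(cs)
\]
locally uniformly in $s\leq0$. The left-hand side is bounded by $C/|s|$ and $U(-\infty)=0$, so the convergence is uniform. This is~\eqref{conv}.
\end{proof}

\section{Onset of energy dissipation}\label{s:after}

For a non-negative solution $Z$ of the equations $\dot Z_j=Z_{j-1}^2-\eps Z_jZ_{j+1}$, define the tail energy and the integrated flux by
\[
F_j(s)=\sum_{i\geq j}\eps^iZ_i^2(s),\qquad \Pi_j(s)=2\eps^j\int_0^sZ_{j-1}^2Z_j.
\]
If $F_l(0)<\infty$, then summing $\frac d{ds}\eps^jZ_j^2=\dot\Pi_j-\dot\Pi_{j+1}$ shows that the dissipated energy
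\begin{equation}\label{Delta}
\Delta(s):=\lim_{j\to\infty}\Pi_j(s)=F_l(0)+\Pi_l(s)-F_l(s)
\end{equation}
is well defined and non-decreasing. The next lemma uses the products $Z_jZ_{j+1}$, as in \cite{Ces}, \cite{CFP}. A version with a logarithmic loss is in \cite{BM}.

\begin{lemma}\label{cubic}
Let $s_0>0$ and $\Gamma=F_l(0)+\Pi_l(s_0)$. For $j\geq l$, with $C$ depending only on $\lambda$,
\[
I_j:=\eps^j\int_0^{s_0}Z_j^3\leq C\Gamma,\qquad \int_0^{s_0}F_j\leq Cs_0^{1/3}\eps^{j/3}\Gamma^{2/3}.
\]
\end{lemma}

\begin{proof}
The energy balance gives $F_j,\Pi_j\leq\Gamma$ on $[0,s_0]$, so $I_j=O(\lambda^j)$. Integrate
\[
\tfrac d{ds}(Z_jZ_{j+1})\geq Z_j^3-\eps Z_jZ_{j+1}^2-\eps Z_jZ_{j+1}Z_{j+2}.
\]
By the H\"older and Young inequalities, for every $a>0$,
\[
I_j\leq C\big(\Gamma+\Pi_{j+1}^{1/2}I_{j+1}^{1/2}+\Pi_{j+1}^{1/2}\Pi_{j+2}^{1/4}I_{j+2}^{1/4}\big)\leq C_a\Gamma+a(I_{j+1}+I_{j+2}).
\]
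Iterating with $a=\eps/4$ gives the first bound. The second follows by H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{after}]
\emph{Part 1. Compactness.} By Theorem~\ref{main} there is $n_0$ such that $W_n(T)>0$ for $n\geq n_0$. These components stay positive for $t\geq T$. The functions
\[
Z_j^N(s)=\frac1{cB^N}\,W_{N+j}\Big(T+\frac s{cB^N}\Big)
\]
solve the same equations as $W$, with $Z_j^N(0)\to B^j$ and $|Z_j^N(0)|\leq C_0B^j$. Fix $s_0>0$. Enlarging $C_0$, we have $Z_j^N\leq2C_0B^j$ on $[0,s_0]$ for $j=n_0-N$ and all large $N$. From $\dot Z_j^N\leq(Z_{j-1}^N)^2$ and induction, the same bound holds for all larger $j$ with $4C_0s_0B^j\leq1$, and each further component is bounded uniformly in $N$.

Thus, along subsequences, $Z^N$ converges locally uniformly to a positive solution $(Z_j)_{j\in\mathbb Z}$ on $[0,\infty)$. It satisfies $Z_j(0)=B^j$, and $Z_j=O(B^j)$ as $j\to-\infty$, locally uniformly in $s$.

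\emph{Part 2. Uniqueness of the limit.} We adapt the weighted estimate of \cite{BFM2}, \cite{BM}. Let $Y$ be the difference and $\bar Z$ the sum of two solutions with these properties. Then
\[
\dot Y_j=\bar Z_{j-1}Y_{j-1}-\tfrac\eps2\big(\bar Z_{j+1}Y_j+\bar Z_jY_{j+1}\big),\qquad Y_j(0)=0.
\]
Repeated integration gives $Y_j=O(B^{kj})$ as $j\to-\infty$, for every $k$. So we may compute
\[
\frac d{ds}\sum_{j\leq l}\Big(\frac\eps2\Big)^jY_j^2\leq-2\Big(\frac\eps2\Big)^{l+1}\bar Z_lY_lY_{l+1}.
\]
By Lemma~\ref{cubic} the integral of the right-hand side is $O(2^{-l})$. Hence $Y=0$.

The whole sequence therefore converges, to a limit which depends only on $\lambda$. Since $B^{-1}Z_{j+1}(s/B)$ has the same properties, $Z_j(s)=B^jZ_0(B^js)$. Setting $U=Z_0$ on $[0,\infty)$ proves the first statement.

\emph{Part 3. Dissipation.} For the limit $Z$, scaling gives
\[
\Delta(s/B)=\eps B^2\Delta(s),\qquad F_j(s/B)=\eps B^2F_{j-1}(s)\geq\eps B^2F_j(s).
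\]
Suppose $\Delta(1)=0$. By~\eqref{Delta}, $F_j=F_j(0)+\Pi_j$ is non-decreasing on $[0,1]$. Lemma~\ref{cubic} with $l=j$ gives
\[
\eps B^2(1-B^{-1})F_j(1)\leq\int_0^1F_j\leq C\eps^{j/3}F_j(1)^{2/3},
\]
that is $F_j(1)\leq C\eps^j$. For large $j$ this contradicts $F_j(1)\geq F_j(0)\geq(\eps B^2)^j$. Thus $\Delta(s)>0$ for all $s>0$.

Let $\Delta^N$ be the dissipated energy of $Z^N$. By~\eqref{Delta} with $l=0$, $\Delta^N(1)$ is bounded. Lemma~\ref{cubic} controls the tails uniformly in $N$, so that
\[
\Delta^N(1)\geq\int_0^1\Delta^N\longrightarrow\int_0^1\Delta>0.
\]
By~\eqref{conv} and dominated convergence, $\|X(T)\|_0=\|X(0)\|_0$. The energy lost at time $T+1/(cB^N)$ is $c^2\eps(\eps B^2)^N\Delta^N(1)$, and $\eps B^2=B^{-2\alpha/(1-\alpha)}$. This proves the two-sided bound along these times. It extends to the intermediate times by monotonicity.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma~\ref{apriori}}

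\paragraph{Lifespan and blow-up rate.} We use a Lyapunov function of a familiar type, cf.\ \cite{Ces}, \cite{JL}. Let $L_n=\sum_{j\geq0}4^{-j}W_{n+j}$. From $W_iW_{i+1}\leq W_i^2+W_{i+1}^2/4$ we get
\[
\dot L_n\geq\big(\tfrac14-2\eps\big)\sum_{j\geq0}4^{-j}W_{n+j}^2\geq\tfrac18L_n^2.
\]
For $n=1$ the middle term is at least a positive multiple of the conserved energy. If $T$ were infinite, $L_1$ would become positive and then explode. So $T<\infty$, and $L_n\leq8/(T-t)$.

Let $\nu_N=\sup_{n\geq N}(-W_n)^+$. By~\eqref{W}, $\nu_N(t)\leq\nu_N(0)+\eps\int_0^t\nu_N^2$. Hence $\nu_N$ is bounded on $[0,T)$ if $N$ is so large that $\eps T\nu_N(0)<1$. The first $N$ components are bounded by conservation of energy. So there is $\delta>0$ with $W_n\geq-\delta/2$ for all $n$ and $t$. Together with the bound on $L_n$, this gives \emph{i}.

\paragraph{A differential Harnack inequality.} Let $a_n=V_{n-1}^2/V_n$, with $V_0=\delta$, and $\mu=13/6$. In the spirit of \cite{LY}, we show that for a large constant $z$
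\begin{equation}\label{harnack}
a_{n+1}<\mu a_n+z\qquad\text{for all }n\geq1,\ t\in[0,T).
\end{equation}
For $z$ large this holds at $t=0$ for all $n$, and for $n=1$ at all times. On a compact time interval it holds for all large $n$, since $a_n\to\delta$. Consider a first time at which equality occurs, at an index $n\geq2$.

At that time $\hat a_j=a_j+6z/7$ satisfies $\hat a_{j+1}\leq\mu\hat a_j$ for all $j$. Hence $u_j=V_j/(\mu^2\hat a_j)$ satisfies $u_{j+1}\geq u_j^2$. Since $u_j$ is bounded, $u_j\leq1$. It follows that $V_{j+1}^2\leq\mu^2V_j^2+\frac67\mu^2zV_{j+1}$, and so
\begin{equation}\label{VV}
V_j\leq4.7\,a_j+4.1\,z,\qquad V_{j+1}\leq\mu V_j+4.1\,z.
\end{equation}
Write $a=a_n$, $a'=a_{n+1}=\mu a+z$ and $g_j=\dot V_j/V_j$. From~\eqref{W} and \emph{i},
\[
g_j\geq a_j-\eps V_{j+1}-\sqrt{8\delta a_j},\qquad g_n\leq a-\eps V_{n+1}+\delta,
\]
where we used $V_{n+1}/V_n=\sqrt{V_{n+1}/a'}\leq3$. Moreover $a_{n-1}\geq(a-z)/\mu$. Therefore
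\begin{align*}
\frac d{dt}(a_{n+1}-\mu a_n)&=a'(2g_n-g_{n+1})-\mu a(2g_{n-1}-g_n)\\
&\leq-\tfrac7{36}a^2-\tfrac13az-z^2+\eps\,\Xi+Ca'\sqrt{\delta a'},
\end{align*}
with $\Xi=a'(V_{n+2}-2V_{n+1})+\mu a(2V_n-V_{n+1})$. By~\eqref{VV} and $2V_n=2\sqrt{a'V_{n+1}}\leq\frac65a'+\frac56V_{n+1}$,
\[
\Xi\leq\mu a\big(2V_n-\tfrac56V_{n+1}\big)+z\big(\tfrac16V_{n+1}+4.1\,a'\big)\leq5.64\,a^2+13.2\,az+5.6\,z^2.
\]
As $\eps\leq1/32$, the derivative is at most $-0.018\,a^2+0.08\,az-0.82\,z^2+Ca'\sqrt{\delta a'}$. The quadratic form is negative definite, so the derivative is negative if $z/\delta$ is large. This contradiction proves~\eqref{harnack}.

Now~\eqref{VV} holds at all times, and gives \emph{ii}. If $V_n\geq K_0$ with $K_0$ large, then $n\geq2$, and~\eqref{VV} gives $V_{n+1}\leq2.2\,V_n$ and $V_{n-1}\geq V_n/2.2$. These imply $\dot V_n>0$. Finally $a_{n+1}\geq V_n/2.2\geq30z$, so $a_{n+2}\leq2.2\,a_{n+1}$ by~\eqref{harnack}. This is the remaining inequality in \emph{iii}.

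\subsection{Proof of Lemma~\ref{positive}}

The functions $R,r,\rho,\kappa,\kappa_+,H$ are evaluated at $x$ unless otherwise indicated. Let
\begin{gather*}
h=2-R,\qquad \vartheta=\frac\theta B=\frac{B-R}8\leq\frac h8,\qquad d=\tau-R,\qquad \nu=\frac1{1-\kappa},\qquad \gamma=\frac px,\\
\hat\gamma=\frac{G(p)}{G(x)},\qquad G_1=\frac{xG[p,x]}{G(x)},\qquad \omega=\frac w{Bx}=\sqrt{\frac{\hat\gamma}{rR}},\qquad \beta=\Big(1-\frac1\rho\Big)(1-\kappa_+).
\end{gather*}
Then $\gamma=1-\vartheta d-S/x$ and $\vartheta R\leq1/8$. For $S=0$ we get $0.45\leq\gamma\leq9/8$. Moreover
\[
\tilde w/w=1-\vartheta(w)R(w)(1/\gamma-1)\in[0.8,1.015],\qquad \tilde w\leq w+\theta(w)\leq1.
\]
This remains true for small $S/x$, and proves the first two claims of the lemma.

\paragraph{The bound on $J$.} By~\eqref{J}, $J/x=(\rho(w)-1)\gamma-(\rho-1)R(\vartheta+d/8)$. For $S=0$ and $d<0$ this is at least $\frac12-\frac7{48}$. For $S=0$ and $0\leq d\leq2.2-R$ it is at least
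\[
\tfrac12-\tfrac1{16}h(2.2-R)-\tfrac7{48}R(4.2-2R)=0.225-0.35R+\tfrac{11}{48}R^2>0.09.
\]
Hence $J\geq x/12$ for small $S/x$.

\paragraph{A formula for $\Phi$.} Using~\eqref{ident} and~\eqref{P2}, the quantity $F=8\Phi/(B^3x)$ can be written as
\begin{align*}
F&=\beta\nu\Big(\hat\gamma-\frac{\kappa\tau}R\Big)-8\vartheta^2HG_1+\vartheta(B\omega-\gamma)\frac Aw+8\eps(\vartheta Y-1),\\
Y&=\gamma\rho(w)-\gamma BP[p,x]-(1+\rho)R+\zeta+BR\,P[P(x),y].
\end{align*}
Let $\bar\gamma=\max(1,\gamma)$. We need the following bounds.
\begin{enumerate}[a)]
\item $\kappa\leq0.065R^2$, $\;\kappa_+(1-\kappa_+)\leq R^4/64$, $\;\beta\geq\frac12-\kappa_+$ and $H\leq\nu$. These follow from~\eqref{ident} and Lemma~\ref{profile}.
\item $G_1\leq\min(\nu\bar\gamma^{3/2},\frac2B\bar\gamma^{0.19})$, $\;\rho(w)\geq\max(B,2(1-\kappa)\bar\gamma^{-3/4})$ and $BP[p,x]\leq\frac{13}6R\bar\gamma^{7/6}$. Here we use~\eqref{PG}, the bound $G'\leq g/(1-\kappa)^2$, and $1-\kappa(p)\geq(1-\kappa)\bar\gamma^{-3/4}$, which follows from $\partial\log\kappa\leq9/4$.
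\item $B\omega-\gamma=8\vartheta(w)\omega\geq0$, and $A/w\geq\frac{12}{13}\cdot1.015^{-1/13}\geq0.92$ by~\eqref{P2} and~\eqref{PG}.
\item $\zeta\geq3.04(\tau-1)^+$, by~\eqref{LY} and $\tau^3\geq\frac{27}4(\tau-1)$.
\item If $d\geq0$, then $BR\,P[P(x),y]\geq R^3$, because $P'(u)\geq Bu^2/G(u)$ and the latter is increasing. If $d<0$, then $BR\,P[P(x),y]\geq RR_+\geq0.48R^3$.
\end{enumerate}
We shall also use the tangent line to $R^{-1/2}$ at $0.64$, which gives
\[
\omega\geq\ell\sqrt{\hat\gamma},\qquad \ell:=1.3-0.68R.
\]
After these bounds are inserted, the resulting minorants of $F$ are uniformly Lipschitz in $\gamma$ and $\hat\gamma$. It is therefore enough to show that they are at least $1/500$ when $S=0$, that is when $\gamma=1-\vartheta d$. We assume this from now on.

We have $\hat\gamma\geq0.45^{1.19}>0.29>\kappa\tau/R$, so $\beta$ may be replaced by any positive lower bound $\beta_0$. The first term of $F$ is then at least
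\begin{equation}\label{T1}
\beta_0-\beta_0\nu(\vartheta G_1+0.065R)d\quad\text{if }d\geq0,\qquad \beta_0+0.9\beta_0(\gamma-1)\quad\text{if }d<0.
\end{equation}
For $1\leq\gamma\leq9/8$ we use $\hat\gamma\geq\gamma^{12/13}\geq1+0.9(\gamma-1)$, $\gamma^{3/2}\leq1+1.55(\gamma-1)$ and $\gamma^{13/6}\leq1+2.4(\gamma-1)$.

\paragraph{The range $R\leq5/4$.} Here $\kappa_+\leq0.04$, and we take $\beta_0=\frac12-R^4/60\geq0.459$. From a),
\begin{equation}\label{nu}
\nu\leq1.1131,\qquad \nu\ell\leq1.3-0.635R,\qquad h\nu^2\leq2-0.85R.
\end{equation}
The last inequality reduces to $R(2-R)(2-\kappa)/(1-\kappa)^2\leq30/13$, which is checked separately for $R\leq1.15$ and $R\geq1.15$. To eliminate $B$, note that for any $\omega_0\leq\ell$, since $2-B\leq0.31$,
\[
-(B-R)\nu^2+0.92B\omega_0\geq-(2-0.85R)+1.84\,\omega_0-e_1,\qquad e_1:=(0.061-0.19R)^+.
\]
We shall use the polynomial
\[
\Psi_0=-0.028-1.735R-0.033R^2\leq-(2-0.85R)+0.92(2\ell-1)+\tfrac14\big(2-0.13R^2-\tfrac{16}3R\big).
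\]

\emph{Case $d\geq0$.} We have $\hat\gamma\geq1-\nu(1-\gamma)\geq0.45$, so $\omega\geq\omega_0:=\ell(1-0.6\nu(1-\gamma))$. Also
\[
Y\geq Y_0:=\gamma\big(2-0.13R^2-\tfrac{13}6R\big)-\tfrac{19}6R+3.04(\tau-1)+R^3.
\]
From $Y_0\leq2\gamma+3.04(\tau-1)-1.6R$, maximizing first in $\tau\leq2.2$ and then in $\vartheta\leq h/8$, we get $\vartheta Y_0\leq4.548\,h/8$. Therefore
\[
8\eps(\vartheta Y-1)\geq\tfrac14(\vartheta Y_0-1)-\tfrac14e_2,\qquad e_2:=(0.137-0.568R)^+.
\]
In $0.92(2\omega_0-\gamma)+Y_0/4$ the coefficient of $-(1-\gamma)$ is at most $1.02-1.24R$, by~\eqref{nu}. Collecting terms,
\begin{align*}
F&\geq\beta_0-\tfrac14-0.0362Rd-\tfrac14e_2+\vartheta\Psi,\\
\Psi&=\Psi_0+0.76(R-1)+\tfrac14R^3-e_1+d\Big(0.76-\frac{\nu^2}2-\frac h8(1.02-1.24R)^+\Big).
\end{align*}
If $\Psi\geq0$, then $F\geq0.1$. Otherwise we replace $\vartheta$ by $h/8$. By~\eqref{nu}, the coefficient of $-d$ in the bound for $8F$ is then at most
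\[
0.625R-0.52+\tfrac12(1.02-1.24R)^+\leq(0.625R-0.52)^+.
\]
Furthermore $2e_1+2e_2\leq(0.4-1.2R)^+$. Expanding, and dropping $0.533R^3-0.384R^4\geq0$, we obtain
\[
8F\geq0.424-1.162R+0.909R^2-(0.4-1.2R)^+-(0.625R-0.52)^+(2.2-R).
\]
On the three intervals determined by the positive parts, the right-hand side equals
\[
0.024+0.038R+0.909R^2,\qquad 0.424-1.162R+0.909R^2,\qquad 1.568-3.057R+1.534R^2.
\]
For $R\geq0$ these are at least $0.024$, $0.05$ and $0.04$ respectively.

\emph{Case $d<0$.} Now $\omega\geq\ell$ and
\[
Y\geq2-0.13R^2-\tfrac{16}3R+0.48R^3-5.2R(\gamma-1).
\]
This minorant is at most $2$, so $\eps=1/32$ is the worst case. Since $0.92+1.3R+1.55(2-0.85R)\leq4.02$, we get from~\eqref{T1}
\[
F\geq\beta_0-\tfrac14+\tfrac h8\big(\Psi_0+0.12R^3-e_1\big)-(\gamma-1)(4.02\,\vartheta-0.41).
\]
As $\gamma-1\leq1/8$, it follows that
\[
8F\geq1.944-3.442R+1.669R^2+R^3(0.273-0.254R)-(0.6-0.5R)^+-2e_1.
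\]
For $1.2\leq R\leq1.25$ this is at least $1.944-3.442R+1.613R^2\geq0.1$. For $R\leq1.2$ it is at least $1.344-2.942R+1.63R^2-2e_1$. The last quadratic is always larger than $0.016$, and it is larger than $0.5$ where $e_1\neq0$.

\paragraph{The range $R\geq5/4$.} Here $0\leq h\leq3/4$, and we may take $\beta_0=0.268+0.256h$. Indeed, for $R\leq1.7$ let $l=0.04+0.256(R-1.25)$. The concave function $l(1-l)-R^4/64$ is positive at $R=1.25$ and at $R=1.7$, so $\kappa_+\leq l$ and $\beta\geq\frac12-l=\beta_0$. For $R\geq1.7$ we have $B\geq1.7$, and
\[
\beta\geq(1-1/B)(1-B^3/32)\geq0.348\geq\beta_0.
\]
By a), $\beta_0\nu\leq0.52$. By b), $8\vartheta HG_1\leq1.1h\bar\gamma^{0.19}$. We drop the third term of $F$, which is non-negative. In both cases below the minorant of $Y$ is less than $3$, so $\eps=1/32$ is again the worst case.

\emph{Case $d\geq0$.} We have $Y\geq1.69-\frac{16}3R+R^3+3.04(R-1)+3.04d$ and $\beta_0\nu G_1\leq0.62$. Hence
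\[
\tfrac14Y-\beta_0\nu G_1d\geq\tfrac14\big(1.69-\tfrac{16}3R+R^3\big)+0.76(R-1)\geq-0.57.
\]
With $Rd\leq(2-h)(0.2+h)$ this gives
\[
F\geq\beta_0-\tfrac14-0.034Rd-\tfrac h8(1.1h+0.57)\geq0.0044+0.12h-0.11h^2\geq0.0044.
\]

\emph{Case $d<0$.} We have $Y\geq1.69-\frac{16}3R+0.48R^3-5.2R(\gamma-1)\geq-5.16-5.2R(\gamma-1)$. The total coefficient of $\gamma-1$ is at least $0.9\beta_0-\vartheta(1.3R+0.21h)\geq0.24-0.18>0$. Hence
\[
F\geq0.018+0.256h-\tfrac h8(1.1h+1.29)\geq0.01.
\]

In all cases $F\geq1/500$, and the lemma is proved.

\end{document}
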